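\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eo}{{\mathbf e}_1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tbr}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\title{Soliton resolution for axisymmetric solutions of the three dimensional Zakharov--Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution outside the radiation cone for the Zakharov--Kuznetsov equation on $\R^3$, for all axisymmetric initial data in the energy space. No smallness, spatial decay or closeness to a solitary wave is assumed. For every $\beta>0$, the solution converges in $H^1(x>\beta t)$ to a finite sum of decoupled solitary waves as $t\to\infty$. A solution with mass $M$ and energy $E<0$ always emits a solitary wave of speed at least $-6E/M$. The proof rests on a monotonicity property for large solutions, which comes from a virial identity special to dimension three, and on a Liouville type theorem for solutions whose mass has a single asymptotic velocity.
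\end{abstract}

\section{Introduction}

The subject of this paper is the three dimensional Zakharov--Kuznetsov equation
\begin{equation}\label{ZK}
u_t+\partial_x(\Delta u+u^2)=0,\qquad t\in\R,\quad z=(x,y)\in\R\times\R^2,
\end{equation}
for a real valued function $u$. It was introduced in \cite{ZK} as a model of ion-acoustic waves in a plasma under a magnetic field parallel to $\eo=(1,0,0)$, and it was justified from the Euler--Poisson system in \cite{LLS}. The equation is not integrable. Its mass and energy are
\[
M(u)=\int_{\R^3}u^2\,dz,\qquad E(u)=\int_{\R^3}\Bigl(\frac12|\nabla u|^2-\frac13u^3\Bigr)dz .
\]

Molinet and Pilod \cite{MP} proved global well-posedness in $H^s(\R^3)$ for $s>1$, and Herr and Kinoshita \cite{HK} proved local well-posedness for $s>-1/2$. We use the following consequence. Each $u_0\in H^1(\R^3)$ gives a solution $u\in C(\R,H^1)$, unique in the class of \cite{HK}, which conserves $M$ and $E$ and is bounded in $H^1$. On bounded time intervals it is a limit in $C_tH^1$ of smooth solutions. We call a function \emph{axisymmetric} if it depends only on $x$ and $|y|$. By uniqueness the flow preserves this property.

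By \cite{GNN,Kw}, the positive solutions in $H^1(\R^3)$ of $-\Delta Q+Q=Q^2$ are the translates of a single radial function $Q$. For $c>0$ let $Q_c(z)=cQ(\sqrt c\,z)$. Then $Q_c(z-ct\eo)$ is a solitary wave of \eqref{ZK}, and scaling and the Pohozaev identities give
\begin{equation}\label{poh}
M(Q_c)=\sqrt c\,M(Q),\qquad 6E(Q_c)+cM(Q_c)=0 .
\end{equation}
Linear waves travel in the cone $x\le-\sqrt3\,|y|$, which we call the radiation cone.

The orbital stability of $Q_c$ is due to de Bouard \cite{dB}. Following the method of Martel and Merle \cite{MM1,MM2}, asymptotic stability was proved by C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} on $\R^2$ and by Farah, Holmer, Roudenko and Yang \cite{FHRY} on $\R^3$. Both proofs contain a spectral condition that is checked numerically. Pilod and Valet treated well separated sums of solitary waves \cite{PV1} and the collision of two nearly equal ones \cite{PV2}.

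The Korteweg--de Vries soliton $q_c(x)=\frac{3c}2\cosh^{-2}(\sqrt c\,x/2)$ also defines a solution, independent of $y$. On the plane it is transversally unstable \cite{RT}. On a cylinder, Yamazaki \cite{Y1} found the exact period at which it loses stability and described the asymptotics in $H^1(x>\beta t)$ in the stable range; see also \cite{Y2}. These results leave open what a solution does once it is far from the solitary waves. Computations \cite{KRS,KSS} indicate that it splits into localized solitary waves and radiation, as the soliton resolution conjecture predicts. For large solutions, decay in certain growing regions was proved in \cite{MMPP}, and a special class of breathers was excluded in \cite{FFMP}. Resolution theorems are known for some integrable equations \cite{ES,GGM}, and for energy critical wave equations under a symmetry assumption \cite{DKM,JL}.

Our main theorem is the following.

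\begin{theorem}\label{main}
Let $u_0\in H^1(\R^3)$ be axisymmetric and let $u$ be the solution of \eqref{ZK} with $u(0)=u_0$. There exist a sequence of speeds $c_1\ge c_2\ge\dots>0$, which may be empty, finite or infinite, and functions $x_j\in C^1([0,\infty),\R)$ such that the following holds.
\begin{enumerate}
\item[\rm(i)] As $t\to\infty$, $\dot x_j(t)\to c_j$ and $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$.
\item[\rm(ii)] For every $\beta>0$ and $0\le\alpha<\pi/3$, the function
\[
r_\beta(t)=u(t)-\sum_{c_j\ge\beta}Q_{c_j}(\cdot-x_j(t)\eo)
\]
satisfies
\[
\norm{r_\beta(t)}_{H^1(x>\beta t)}+\norm{r_\beta(t)}_{L^2(x>\beta t-|y|\tan\alpha)}\to0\quad\text{as }t\to\infty .
\]
\item[\rm(iii)] $\sum_jM(Q_{c_j})\le M(u_0)$ and $\sum_jE(Q_{c_j})\le E(u_0)$.
\end{enumerate}
\end{theorem}

By (iii) and \eqref{poh}, the sum in (ii) is finite and $\sum_jc_jM(Q_{c_j})\ge-6E(u_0)$. This gives a criterion for the emergence of a solitary wave.

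\begin{corollary}\label{cor}
If $E(u_0)<0$ in Theorem \ref{main}, then at least one solitary wave is present, and $c_1\ge-6E(u_0)/M(u_0)$.
\end{corollary}

\begin{remark}
The corollary describes the nonlinear stage of the transverse instability for a wide piece of the planar wave. Let $u_0=q_c(x)\chi(|y|-R)$, where $\chi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The energy of $q_c$ on the line is $-\frac3{10}c$ times its mass. Hence, for large $R$, the solution resolves into spherical solitary waves, and the fastest has speed at least $\frac95c-O(R^{-1})$.
\end{remark}

\begin{remark}
Theorem \ref{main} says nothing about the interior of the radiation cone, and we do not know how to remove the symmetry assumption. Its essential use is Step 3 in the proof of Proposition \ref{prop-mono}, where a virial identity is centered on a fixed axis.
\end{remark}

The rigidity statement behind Theorem \ref{main} needs no symmetry. By a \emph{weak solution} we mean a distributional solution in $L^\infty(\R,H^1(\R^3))$.

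\begin{theorem}\label{liouville}
Let $c>0$ and let $u$ be a weak solution of \eqref{ZK} such that for every $\eps>0$
\[
\lim_{t\to\pm\infty}\int_{|z-ct\eo|>\eps|t|}u(t,z)^2\,dz=0 .
\]
Then $u=0$ or $u(t,z)=Q_c(z-z_0-ct\eo)$ for some $z_0\in\R^3$.
\end{theorem}

The solution is not assumed to be compact modulo translations. Thus the theorem also excludes clusters of solitary waves that separate sublinearly in both time directions.

We now outline the proofs. The monotonicity formulas of \cite{MM1,CMPS} control the flux through a moving plane only while the solution is small near that plane. A large solution may concentrate anywhere. We show that the flux of $-6E-cM$ through a plane of speed $c$ is nevertheless nonnegative on average. To do so we pass to an invariant measure on the set of limits of the solution. For this measure a transverse virial identity shows that a localized wave of mass $M$ and energy $E$ moves with mean speed $-6E/M$, whatever its shape. The averaged flux is then a square. The relation between the speed and $E/M$ is exact because, in dimension three, the scaling of \eqref{ZK} preserves the symplectic form. This monotonicity, together with a convexity argument in $c$, confines the mass in $x>\beta t$ to finitely many rays and shows that the limits along each ray satisfy the hypothesis of Theorem \ref{liouville}.

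To prove Theorem \ref{liouville} we continue the spatial Fourier transform of $u$ analytically along the complex level sets of the dispersion relation. Its only singularity is a simple pole, and the positivity of $u^2$ then forces uniform localization. The same continuation shows that, in the moving frame, $u_t$ decays faster than any exponential. A Carleman estimate gives $u_t=0$.

Several of the tools have earlier sources. The comparison of mass and energy fluxes is inspired by Tao \cite{T}. A transverse virial identity was used for the Kadomtsev--Petviashvili equation in \cite{TF}. Two-point functionals of conserved densities appear in \cite{PlV}, and the mass transport principle in \cite{BLPS}. Analytic continuation along a Fermi surface is the method of Kuchment and Vainberg \cite{KV}, and the passage through super-exponential decay goes back to Froese and Herbst \cite{FH}.

The paper is organized as follows. Section 2 collects the local conservation laws. Section 3 proves Theorem \ref{liouville}. Section 4 proves the monotonicity property for large solutions. Section 5 identifies the asymptotic speeds, and Section 6 completes the proof of Theorem \ref{main}.

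\section{Preliminaries}

A weak solution has $u_t\in L^\infty(\R,H^{-2})$. Hence it belongs to $C(\R,L^2)$, and $K=\sup_t\norm{u(t)}_{H^1}$ is finite. Constants may depend on $K$. Integrals without a domain are taken over $\R^3$. A \emph{cube} is a unit cube $\Gamma$ of the lattice $\Z^3$. The Sobolev inequality gives
\begin{equation}\label{cube}
\int_\Gamma|u|f^2\lesssim\norm u_{L^2(\Gamma)}\norm f_{H^1(\Gamma)}^2 .
\end{equation}
If $u$ is axisymmetric, comparison with disjoint rotated copies of $\Gamma$ gives
\begin{equation}\label{axis}
\norm u_{L^2(\Gamma)}^2\lesssim\frac{M(u)}{1+\operatorname{dist}(\Gamma,\R\eo)} .
\end{equation}
For $c>0$ we introduce the densities
\begin{align*}
w&=\Delta u+u^2,\qquad j=\tfrac43u^3-2u_x^2-|\nabla u|^2,\qquad \ell_c=2u^3-3|\nabla u|^2-cu^2,\\
d_c&=3w^2+6|\nabla u_x|^2+2cu_x^2+4c|\nabla u|^2+c^2u^2-12uu_x^2-\tfrac{10}3cu^3,\\
D&=u^2+|\nabla u|^2+w^2+|\nabla u_x|^2 .
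\end{align*}
Then $\int\ell_c=-6E(u)-cM(u)$, and
\begin{equation}\label{alg}
j-cu^2=\ell_c+2\bigl(|\nabla_yu|^2-\tfrac13u^3\bigr).
\end{equation}

\begin{lemma}\label{lem-id}
Let $u$ be a weak solution and let $\phi(t,z)$ be smooth and bounded with bounded derivatives. Then
\begin{equation}\label{mass}
\frac d{dt}\int\phi u^2=\int\Bigl((\phi_t+\Delta\phi_x)u^2-\phi_x|\nabla u|^2-2u_x\nabla\phi\cdot\nabla u+\frac43\phi_xu^3\Bigr).
\end{equation}
If $\phi=\phi(t,x)$, the right side equals $\int((\phi_t+\phi_{xxx})u^2+\phi_xj)$. If in addition $u\in L^2(I,H^2)$ for an interval $I$, then on $I$
\begin{equation}\label{ell}
\frac d{dt}\int\phi\,\ell_c=\int\Bigl((\phi_t+c\phi_x)\ell_c+\phi_xd_c-\phi_{xxx}(3u_x^2+cu^2)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
For smooth solutions, integration by parts gives \eqref{mass}. With $\mathsf e=\frac12|\nabla u|^2-\frac13u^3$ it also gives
\[
\frac d{dt}\int\phi\,\mathsf e=\int\Bigl(\phi_t\mathsf e-\phi_x\bigl(\tfrac12w^2+|\nabla u_x|^2-2uu_x^2\bigr)+\tfrac12\phi_{xxx}u_x^2\Bigr).
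\]
The two identities imply \eqref{ell}. In general we mollify in $z$. The mollified function $u^\eps$ solves \eqref{ZK} with the error $\partial_x((u^\eps)^2-(u^2)^\eps)$. This error tends to zero in $L^2_{t,\rm loc}H^{-1}$, which suffices for \eqref{mass}. If $u\in L^2(I,H^2)$, it tends to zero in $L^2(I,L^2)$ because $\norm{uu_x}_{L^2}\lesssim\norm u_{H^1}\norm u_{H^2}$. This suffices for \eqref{ell}.
\end{proof}

In particular weak solutions conserve mass. Taking a cutoff of scale $B|t|$ in \eqref{mass}, we obtain
\begin{equation}\label{speed}
\limsup_{t\to\pm\infty}\int_{|z|>B|t|}u(t)^2\lesssim B^{-1}.
\end{equation}

In the rest of this section and in Sections 4--6, $u$ is the solution in Theorem \ref{main} and $M=M(u_0)$. Fix $\theta\in C^\infty(\R)$, positive on $(-1,1)$ and zero elsewhere, with $\int_\R\theta^2=1$. Let $\psi(s)=\int_{-\infty}^s\theta^2$. For $X\in\R$ and $R\ge1$ define
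\[
N(t,X,R)=\int\psi\Bigl(\frac{x-X}R\Bigr)u(t)^2,\qquad
\Lambda_c(t,X,R)=\int\psi\Bigl(\frac{x-X}R\Bigr)\ell_c(t).
\]
These functions are bounded, and
\begin{equation}\label{affine}
\Lambda_{c+h}=\Lambda_c-hN,\qquad0\le N\le M .
\end{equation}

\begin{lemma}\label{lem-small}
Let $c>0$, and let $X(t)$ and $R(t)\ge1$ be Lipschitz on $[t_1,t_2]$. Set $\phi=\psi((x-X(t))/R(t))$ and $\Lambda(t)=\Lambda_c(t,X(t),R(t))$.
\begin{enumerate}
\item[\rm(i)] We have $\int\phi_xd_c\ge-CR^{-1}$ for almost every $t$, and
\[
\Lambda(t_2)-\Lambda(t_1)\ge\int_{t_1}^{t_2}\Bigl(\int\bigl(\phi_xd_c+(\phi_t+c\phi_x)\ell_c\bigr)dz-CR^{-3}\Bigr)dt .
\]
\item[\rm(ii)] For every square $S\subset\R^2_{t,x}$ of side $A\ge1$, $\int_{S\times\R^2}(D+|d_c|)\lesssim A$.
\item[\rm(iii)] For each compact interval $I\subset(0,\infty)$ there exist $m_I,k_I>0$ with the following property. Suppose that $c\in I$, and that $|\dot X-c|+|\dot R|\le c/2$ and $\int_{|x-X|\le R}u^2\le m_I$ on $[t_1,t_2]$. Then
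\[
\Lambda(t_2)-\Lambda(t_1)\ge\int_{t_1}^{t_2}\Bigl(k_I\int\phi_x(u^2+|\nabla u|^2)dz-CR^{-3}\Bigr)dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta=\sqrt{\phi_x}$, so that $\vartheta_x^2\lesssim R^{-3}$, and let $m=\int_{|x-X|\le R}u^2$. We apply H\"older's inequality, and then $\norm f_{L^4}^2\le\eps\norm{\nabla f}_{L^2}^2+C_\eps\norm f_{L^2}^2$ to $\vartheta u$ and $\vartheta u_x$. This gives
\begin{equation}\label{cubic}
\int\phi_x|u|(u^2+u_x^2)\le m^{1/2}\Bigl(\eps\int\phi_x|\nabla u_x|^2+C_\eps\int\phi_x(u^2+|\nabla u|^2)+C_\eps R^{-3}\Bigr).
\end{equation}
Hence $\int\phi_xd_c\ge\int\phi_x(w^2+|\nabla u_x|^2)-CR^{-1}$. For the smooth approximations of $u$, \eqref{ell} therefore bounds $\iint\phi_x(w^2+|\nabla u_x|^2)$. Under the approximation the quadratic terms of $d_c$ are lower semicontinuous. The cubic terms converge, since $\vartheta u_x$ converges in $L^2_tL^4$ by interpolation. This proves (i).

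Taking $X$ constant and $R=A$ gives the bound on $D$ in (ii), and \eqref{cube} gives the bound on $d_c$. In (iii) we have $|\phi_t+c\phi_x|\le\frac c2\phi_x$. The quadratic terms then dominate $\phi_x(6|\nabla u_x|^2+2c|\nabla u|^2+\frac12c^2u^2)$, and \eqref{cubic} absorbs the cubic terms if $m$ is small.
\end{proof}

\section{Liouville property}

This section proves Theorem \ref{liouville}. We scale to $c=1$ and replace $u(t,z)$ by $u(t,z+t\eo)$. Then
\begin{gather}
u_t+\partial_x(\Delta u-u+u^2)=0,\label{ZKm}\\
\lim_{t\to\pm\infty}\int_{|z|>\eps|t|}u(t)^2=0\quad\text{for every }\eps>0.\label{hyp}
\end{gather}
Both conditions are invariant under rotations about the $x$-axis and under $(t,z)\mapsto(-t,-z)$. We call these maps \emph{the symmetries}.

\subsection{Exponential weights}

Let $\nu$ be a unit vector with $\nu_1>1/2$. For $p\in\R^3$ we have
\begin{equation}\label{B}
\mathcal B(p):=\nu_1|p|^2+2p_1\,\nu\cdot p\ge(2\nu_1-1)|p|^2 .
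\end{equation}
Given $\eps_0>0$, call a cube \emph{heavy} at time $t$ if $\norm{u(t)}_{L^2(\Gamma)}\ge\eps_0$. Let $X(t)$ be the maximum of $0$ and of the values of $\nu\cdot z$ on the heavy cubes. This function is locally bounded because $u\in C(\R,L^2)$.

\begin{lemma}\label{lem-exp}
Let $u$ be any weak solution of \eqref{ZKm} and let $0<\rho<2$. There exist $\eps_0,\kappa_0,C>0$, locally uniform in $\rho$, such that for $\kappa\le\kappa_0$, $b\in\R$ and $\phi=1+\tanh(\frac\rho2(\nu\cdot z+\kappa t-b))$,
\[
\frac d{dt}\int\phi u^2\le Ce^{\rho(X(t)+\kappa t-b)} .
\]
\end{lemma}

\begin{proof}
Write $\nabla\phi=r^2\nu$ with $r>0$, and let primes denote derivatives in the direction $\nu$. Then $2r'^2-rr''=\rho^2r^2/4$. For $f=ru$, integration by parts gives
\[
\int r^2\mathcal B(\nabla u)=\int\mathcal B(\nabla f)+3\nu_1\int rr''u^2 .
\]
In the moving frame, \eqref{mass} has the extra term $-\int\phi_xu^2$. It becomes
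\[
\frac d{dt}\int\phi u^2=-\int\mathcal B(\nabla f)-\Bigl(\nu_1\bigl(1-\tfrac{\rho^2}4\bigr)-\kappa\Bigr)\int f^2+\frac43\nu_1\int uf^2 .
\]
Take $\kappa_0\le\frac12\nu_1(1-\rho^2/4)$. For small $\eps_0$, \eqref{cube} and \eqref{B} absorb the cubic term on the cubes that are not heavy. On the heavy cubes, $r^2\lesssim e^{\rho(X(t)+\kappa t-b)}$.
\end{proof}

For $\sigma=(\sigma_1,\sigma')\in\R\times\R^2$ and $r>0$ define
\[
g(t,\sigma)=\int e^{\sigma\cdot z}u(t)^2,\quad
K_r=\Bigl\{|\sigma_1|<\frac r2,\ |\sigma'|<\frac{\sqrt3\,r}2\Bigr\},\quad T_r=\R^3+iK_r .
\]

\begin{lemma}\label{lem-g}
Assume \eqref{hyp}. In the notation of Lemma \ref{lem-exp},
\begin{equation}\label{gX}
g(t,\rho\nu)\lesssim\int_0^\infty e^{-\rho\kappa_0s}e^{\rho X(t-s)}ds .
\end{equation}
Moreover, $g(t,\sigma)\le C_\eps e^{\eps|t|}$ for every $\eps>0$, locally uniformly in $\sigma\in K_2$.
\end{lemma}

\begin{proof}
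By \eqref{hyp}, $X(t)=o(|t|)$, and for $\kappa=\kappa_0$ we have $\int\phi u^2\to0$ as $t\to-\infty$. We integrate Lemma \ref{lem-exp} from $-\infty$ to $t$, multiply by $e^{\rho b}$ and let $b\to\infty$. This gives \eqref{gX}, and hence the last bound for $\sigma=\rho\nu$. By the symmetries the bound also holds when $\nu_1<-1/2$. Finally, $g$ is convex in $\sigma$, and each $\sigma\in K_2$ is a convex combination of the vectors $(\pm1,\sigma')$, for which the bound is known.
\end{proof}

\subsection{Analytic continuation}

For $\zeta=(\xi,\eta)\in\C\times\C^2$ let
\[
F(t,\zeta)=\int e^{-i\zeta\cdot z}u(t),\quad G(t,\zeta)=\int e^{-i\zeta\cdot z}u(t)^2,\quad\Omega(\zeta)=\xi(\xi^2+\eta_1^2+\eta_2^2+1).
\]
By Lemma \ref{lem-g}, $F$ is holomorphic in $T_1$, $G$ is holomorphic in $T_2$, and both grow subexponentially in $t$. The equation reads $F_t=i\Omega F-i\xi G$. Let $H=\{\im\Omega=0\}$, and define on $T_2\setminus H$ the holomorphic function
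\begin{equation}\label{Ft}
\tilde F(t,\zeta)=\mp i\xi\int_0^\infty e^{\pm i\Omega s}G(t\mp s,\zeta)\,ds\qquad\text{where }\pm\im\Omega>0 .
\end{equation}
Then $\tilde F=F$ on $T_1\setminus H$. At $\zeta=i\sigma$ we have $\Omega=iq$ with $q=\sigma_1(1-|\sigma|^2)$, and
\begin{equation}\label{Freal}
\tilde F(t,i\sigma)=\pm\sigma_1\int_0^\infty e^{-|q|s}g(t\mp s,\sigma)\,ds\qquad\text{where }\pm q>0 .
\end{equation}

A function that is holomorphic in $T_r\setminus H$ is called \emph{regular} at $\zeta\in T_r$ if it extends holomorphically to a neighborhood of $\zeta$. The extension is unique since $H$ has empty interior. The difference $\tilde F(t)-e^{i\Omega t}\tilde F(0)$ is holomorphic in $T_2$, so the regular points of $\tilde F(t)$ do not depend on $t$. A \emph{level path} is a path on which $\Omega$ is a real constant and $\nabla\Omega\ne0$. The next lemma is a form of Hartogs' theorem.

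\begin{lemma}\label{lem-hartogs}
Let $f$ be holomorphic in $T_r\setminus H$. If $f$ is regular at one point of a level path in $T_r$, then it is regular at every point of the path.
\end{lemma}

\begin{proof}
Let $\omega$ be the value of $\Omega$ on the path. Near a point of the path choose holomorphic coordinates $(s,p)$, with $s=\Omega-\omega$ in a disc and $p$ in a ball $P\subset\C^2$. It suffices to show that regularity at one point of $\{0\}\times P$ implies regularity at all of them.

Suppose that $f$ is holomorphic and bounded on $\{|s|<3\delta\}\times P_0$, where $P_0\Subset P$ is a small ball. Take balls $P_0\Subset P_1\Subset P_2\Subset P$. By the three balls inequality there is $\gamma\in(0,1)$ such that
\[
\sup_{P_1}|a|\le\bigl(\sup_{P_0}|a|\bigr)^\gamma\bigl(\sup_{P_2}|a|\bigr)^{1-\gamma}
\]
for every $a$ holomorphic in $P$. For $0<\eps<\delta$, expand $f=\sum_ka_k(p)(s-i\eps)^k$. Then $|a_k|\le C\delta^{-k}$ on $P_0$ and $|a_k|\le C_\eps(\eps/2)^{-k}$ on $P_2$. Hence for $p\in P_1$ the series converges when $|s-i\eps|<\delta^\gamma(\eps/2)^{1-\gamma}$. For small $\eps$ this disc contains $s=0$. On its part below the real axis, the sum equals $f$ for $p\in P_0$, and therefore for all $p\in P_1$.
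\end{proof}

\begin{proposition}\label{prop-pole}
The function $\Omega\tilde F$ is regular at $i\nu$ for every unit vector $\nu$ with $1/4<\nu_1<3/4$.
\end{proposition}

\begin{proof}
By the symmetries we may assume $\nu=(\nu_1,\sqrt{1-\nu_1^2},0)$. We take $t=0$. Let $U$ be the open subset of $\C^3$ with coordinates $(\xi,\eta_2,s)$ given by
\[
\tfrac14<|\xi|<\tfrac34,\qquad|\eta_2|<\tfrac1{10},\qquad|s|<\tfrac1{50},\qquad\eta_1=i\sqrt{1+\xi^2+\eta_2^2-s/\xi}.
\]
The number under the square root is at distance less than $2/3$ from $1$. On $U$ we have $\Omega=s$ and $|\im\eta|<\sqrt2$. Thus $i\nu\in U\subset T_2$.

\emph{Step 1. $\tilde F$ is regular on $U\cap\{s\ne0\}$.} Let $s\ne0$ be real. Within $U$, a level path leads to the point with $\xi=\frac12\operatorname{sgn}s$ and $\eta_2=0$. We continue by moving $\xi$ along the real axis toward $0$. Then $1+\xi^2-s/\xi$ decreases, and before it reaches $0$ the path enters $T_1$. Lemma \ref{lem-hartogs} applies.

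\emph{Step 2. If $|\sigma'|=1.7$, then}
\begin{equation}\label{cesaro}
\int_{-T}^Tg(t,(0,\sigma'))\,dt\lesssim T\qquad(T\ge1).
\end{equation}
The points $(0,\tau\sigma'/|\sigma'|)$ with $|\im\tau|<\sqrt3$ and $\tau\ne\pm i$ lie in $T_2$ and are joined to one another by level paths with $\Omega=0$. Some of them are real. So $\tilde F$ is bounded near $(0,i\sigma')$. Applying \eqref{Freal} with $\sigma=(\pm1/T,\sigma')$ and $T$ large, we get
\[
\int_0^Tg(\pm t,(\pm1/T,\sigma'))\,dt\lesssim T .
\]
This controls the region $|x|\le T$ in \eqref{cesaro}. For $|t|\le T$, Lemma \ref{lem-g} controls the remaining region:
\[
\int_{|x|>T}e^{\sigma'\cdot y}u(t)^2\le e^{-T/2}\sum_\pm g(t,(\pm\tfrac12,\sigma'))\lesssim1 .
\]

\emph{Step 3.} The disc of radius $\sqrt2$ is contained in a regular hexagon with vertices $\sigma_k'$ of length $1.7$. Hence $|G(t,\zeta)|\le\sum_kg(t,(0,\sigma_k'))$ at the points of $U$ where $\xi$ is real. At those points, \eqref{Ft} and \eqref{cesaro} give $|\tilde F|\le C/|\im s|$.

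By Step 1 we can write $\tilde F=\sum_{k\in\Z}a_k(\xi,\eta_2)s^k$ with holomorphic coefficients. On the circle $|s|=\delta$ we have $|s^2-\delta^2|=2\delta|\im s|$. So for real $\xi$ the function $(s^2-\delta^2)\tilde F$ is $O(\delta)$ on this circle, and
\[
|a_{-k-2}-\delta^2a_{-k}|\lesssim\delta^{k+1}\qquad(k\ge0).
\]
Letting $\delta\to0$, we find $a_k=0$ for $k\le-2$ and real $\xi$. The same holds for all $\xi$ by analyticity.
\end{proof}

\subsection{Uniform localization}

\begin{proposition}\label{prop-loc}
For every $\sigma\in K_2$, $\sup_tg(t,\sigma)<\infty$.
\end{proposition}

\begin{proof}
Fix $\nu$ with $\nu_1=3/5$, and choose $\eps_0,\kappa_0$ in Lemma \ref{lem-exp} uniformly for $\frac12\le\rho\le\frac32$. We claim that $X$ is bounded.

By \eqref{mass} the local mass is Lipschitz in time. So there is $\tau_0>0$ such that, whenever $X(t)>0$,
\begin{equation}\label{lower}
g(t',\rho\nu)\gtrsim e^{\rho X(t)}\qquad(|t'-t|\le\tau_0,\ \tfrac12\le\rho\le\tfrac32).
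\end{equation}
Let $q(\rho)=\nu_1\rho(1-\rho^2)$. By Proposition \ref{prop-pole} there is a constant $a$, independent of $t$, such that
\[
\tilde F(t,i\rho\nu)-\frac a{1-\rho}
\]
is holomorphic for $\rho$ in a fixed complex disc centered at $1$. We use \eqref{Freal} with $t=0$ and with real $\rho$ such that $q(\rho)=\pm1/T$. It gives $\int_0^Tg(\mp s,\rho\nu)ds\lesssim T$. With \eqref{lower} we obtain
\[
X(t)\le2\log(1+|t|)+C .
\]

Suppose that $X$ is unbounded. Choose $t_n$ at which $X(t)-3\log(1+|t|/n)$ is within $1$ of its supremum. Then $X_n=X(t_n)\to\infty$ and
\[
X(t_n+s)\le X_n+1+3\log(1+|s|).
\]
By \eqref{gX}, $g(t_n+s,\rho\nu)\lesssim e^{\rho X_n}(1+|s|)^5$ for $\frac12\le\rho\le\frac32$. Hence the holomorphic functions
\[
h_n(\rho)=e^{-\rho X_n}\Bigl(\tilde F(t_n,i\rho\nu)-\frac a{1-\rho}\Bigr)
\]
satisfy $|h_n|\lesssim|\re q(\rho)|^{-6}$ near $\rho=1$. Now $\log|h_n|$ is subharmonic and $\log|\re q|$ is locally integrable, so the $h_n$ are locally uniformly bounded. A subsequence converges to a holomorphic function $h$. By \eqref{Freal} and \eqref{lower}, $h$ is bounded below by a positive constant for real $\rho<1$ near $1$. By \eqref{Freal}, $h\le0$ for real $\rho>1$. This contradicts the continuity of $h$, and the claim follows.

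By \eqref{gX} and the symmetries, $g(t,\nu)$ is bounded in $t$ whenever $|\nu_1|=3/5$. Therefore $\sup_t\int e^{\delta|z|}u^2<\infty$ for some $\delta>0$. So for every value of $\eps_0$ the heavy cubes remain in a bounded set. The proof of Lemma \ref{lem-g} now gives the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{liouville}}

Let $h(z)=\frac12|x|+\frac{\sqrt3}2|y|$, the support function of $K_1$. Let $\mathcal E_r$ be the class of smooth functions $f(t,z)$ such that $e^{\gamma h}\partial_z^kf$ is bounded on $\R\times\R^3$ for all $\gamma<r$ and all multi-indices $k$.

\emph{Step 1. $u\in\mathcal E_1$.} We use weighted smoothing, as in \cite{K,Y1}. By Proposition \ref{prop-loc}, $f_\pm=e^{\pm x/4}u\in L^\infty L^2$. For real $\zeta$ we have $\pm\im\Omega(\zeta\pm\frac i4\eo)\gtrsim1+|\zeta|^2$. So for $s\ge0$, \eqref{Ft} and the Sobolev product estimate give
\[
\norm{f_\pm}_{L^\infty H^{s+1/4}}\lesssim\norm{uf_\pm}_{L^\infty H^{s-1/2}}\lesssim\norm u_{L^\infty H^{\max(s,1)}}\norm{f_\pm}_{L^\infty H^s}.
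\]
Since $u=(f_++f_-)/(2\cosh(x/4))$, induction shows that $u\in L^\infty H^s$ for all $s$. Interpolation on unit balls with Proposition \ref{prop-loc} gives $u\in\mathcal E_1$. By the equation, $v=u_t$ also belongs to $\mathcal E_1$, and
\begin{equation}\label{veq}
v_t+\partial_x(\Delta v-v+2uv)=0 .
\end{equation}

\emph{Step 2. Two level paths.} Let $\nu=(\frac12,\frac{\sqrt3}2,0)$, and use the coordinates $a=\xi+\eta_1/\sqrt3$, $b=\xi-\eta_1/\sqrt3$ and $\eta_2$. Then
\[
2\Omega=p(a)+p(b),\qquad p(a)=a^3+(1+\eta_2^2)a .
\]
If $b$ and $\eta_2$ are real, then $\im\zeta=(\im a)\nu$. If $\eta_2=0$, then $\zeta\in T_2$ exactly when $|\im a|+|\im b|<2$. For $\omega\in\R$, let $\zeta_\omega$ be the point with $a=i$, $\eta_2=0$ and $b$ the real solution of $p(b)=2\omega$. In particular $\zeta_0=i\nu$.

(a) Let $b,\eta_2$ be real, $\im a>0$ and $\Omega=\omega\in\R$. The condition $\im p(a)=0$ means
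\[
\im a=\sqrt{1+3(\re a)^2+\eta_2^2}.
\]
We shrink $(\re a,\eta_2)$ linearly to $0$, define $\im a$ by this formula, and solve $p(b)=2\omega-p(a)$ for real $b$. This is a level path ending at $\zeta_\omega$, along which $\im a$ does not increase.

(b) Let $\omega\ne0$. Put $\eta_2=0$ and $a=i\tau$, and let $\tau$ decrease from $1$ to $0$. Starting from $\zeta_\omega$, continue the root $b$ of
\[
b^3+b=2\omega-i(\tau-\tau^3).
\]
We have $0\le\tau-\tau^3\le\frac2{3\sqrt3}$. On the lines $|\im b|=1/\sqrt3$ we have $|\im(b^3+b)|\ge\frac2{3\sqrt3}$, with equality only if $\re b=0$, and in that case $\re(b^3+b)=0\ne2\omega$. So the root stays in the strip $|\im b|<1/\sqrt3$, where $3b^2+1\ne0$. At $\tau=0$ it is real. Since $1+1/\sqrt3<2$, we have a level path in $T_2$ from $\zeta_\omega$ to a real point.

By (b), Lemma \ref{lem-hartogs} and Proposition \ref{prop-pole}, $\Omega\tilde F$ is regular at $\zeta_\omega$ for every $\omega\in\R$.

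\emph{Step 3. $v\in\mathcal E_r$ for all $r$.} Suppose $v\in\mathcal E_r$ with $r\ge1$. Then $2uv\in\mathcal E_{r+1}$. Its Fourier transform $G_v$ is holomorphic in $T_{r+1}$. It decays rapidly in $\re\zeta$, uniformly in $t$ and locally uniformly in $\im\zeta$. Define $\tilde F_v$ on $T_{r+1}\setminus H$ by \eqref{Ft} with $G_v$ in place of $G$. On $T_r$ it coincides with the Fourier transform of $v$. On $T_2$, $G_v=G_t$ and hence $\tilde F_v=i\Omega\tilde F-i\xi G$.

Thus $\tilde F_v$ is regular at every $\zeta_\omega$. By (a) and Lemma \ref{lem-hartogs}, for real $b,\eta_2$ it is holomorphic in $a$ on the strip $-1<\im a<r+1$. On smaller strips, \eqref{Ft} gives
\[
|\tilde F_v|\le C_k(1+|\zeta|)^{-k}|\im p(a)|^{-1}\qquad\text{for all }k .
\]
As a function of $\im a$, $-\im p(a)$ is a monic cubic polynomial. So the integral of $\log^+(1/|\im p(a)|)$ over unit discs is uniformly bounded. The sub-mean value inequality for $\log|\tilde F_v|$ therefore removes the factor $|\im p(a)|^{-1}$. Shifting the contour in the Fourier inversion formula, we find that $e^{\gamma\nu\cdot z}\partial_z^kv$ is bounded for $0\le\gamma<r+1$. By the symmetries the same holds for every unit vector with $|\nu_1|=1/2$. Hence $v\in\mathcal E_{r+1}$.

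\emph{Step 4. $v=0$.} Let $\gamma\ge1$. Suppose that $W,g_0,g_1$ have compact support in $t$, belong to all $\mathcal E_r$, and satisfy $W_t+\partial_x(\Delta W-W)=g_0+\partial_xg_1$. We claim that
\begin{equation}\label{carleman}
\norm{e^{\gamma x}W}_{L^\infty_xL^2_{t,y}}\le\frac C\gamma\sum_{k=0,1}\norm{e^{\gamma x}g_k}_{L^1_xL^2_{t,y}}
\end{equation}
with an absolute constant $C$.

After a Fourier transform in $(t,y)$ the operator becomes $P(\partial_x)$, where $P(s)=s^3-(1+|\eta|^2)s+i\tau$. Its roots $s_j$ are $2i\delta$ and $-i\delta\pm\kappa$, with $\delta$ real and $\kappa^2=1+|\eta|^2+3\delta^2$. They satisfy $|s_j|\le2\kappa/\sqrt3$ and $|s_i-s_j|\ge\kappa$ for $i\ne j$. By Minkowski's inequality it suffices to bound by $C/\gamma$, for almost every $(\tau,\eta)$, the inverse Fourier transforms of $s^k/P(s)$ on the line $\re s=-\gamma$, for $k=0,1$.

If $\kappa<\gamma/2$, then $|P(s)|\gtrsim|s|^3$ on this line, and we integrate directly. If $\kappa\ge\gamma/2$ and $\kappa\ne\gamma$, we use partial fractions. The coefficients $s_j^k/P'(s_j)$ are $O(1/\kappa)$, and the inverse transform of each $1/(s-s_j)$ is bounded by $1$. This proves \eqref{carleman}.

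Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. By \eqref{veq} we may take
\[
W=\chi(t/T)v,\qquad g_1=-2uW,\qquad g_0=T^{-1}\chi'(t/T)v .
\]
Since $u\in L^1_xL^\infty_{t,y}$, the term $g_1$ is absorbed for a large fixed $\gamma$. The term $g_0$ is $O(T^{-1/2})$. Letting $T\to\infty$ gives $v=0$.

Therefore $u=(1-\Delta)^{-1}u^2$ is independent of $t$ and is either zero or positive. In the second case it is a translate of $Q$. \qed

\section{Monotonicity for large solutions}

We return to the axisymmetric solution $u$. In contrast to Lemma \ref{lem-small} (iii), the next result needs no smallness near the cutoff.

\begin{proposition}\label{prop-mono}
Let $c,A>0$. As $R\to\infty$,
\[
\Lambda_c(t+T,X+cT,R)\ge\Lambda_c(t,X,R)-o(1),
\]
uniformly in $t,X\in\R$ and $0\le T\le AR$.
\end{proposition}

\begin{proof}
Take sequences $R_n\to\infty$, $t_n$, $X_n$ and $T_n\le AR_n$. Define
\[
\varphi_n(t,x)=\frac{\chi_n(t)}{R_n}\,\theta^2\Bigl(\frac{x-X_n-c(t-t_n)}{R_n}\Bigr),
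\]
where $\chi_n(t)$ is the minimum of $1$ and of $R_n^{-1/2}\operatorname{dist}(t,\R\setminus[t_n,t_n+T_n])$. By both assertions of Lemma \ref{lem-small} (i), it suffices to prove that along a subsequence
\begin{equation}\label{goal}
\liminf_{n\to\infty}\iint\varphi_nd_c\,dz\,dt\ge0 .
\end{equation}
The function $\varphi_n$ is supported in a square of side $CR_n$. It satisfies $0\le\varphi_n\lesssim R_n^{-1}$, and its Lipschitz constant is $O(R_n^{-3/2})$.

\emph{Step 1. An invariant measure.} Let $\tau_{s,a}v(t,z)=v(t+s,z+a\eo)$. Let $\mathcal S$ be the closure of $\{\tau_{s,a}u\}$ for the topology of convergence in $L^2_{\rm loc}$, locally uniformly in time. It is compact and metrizable. Its elements are axisymmetric weak solutions bounded by $K$ in $H^1$.

For a density $f$, evaluated on $v\in\mathcal S$, write
\[
\tbr f(v)=\int_0^1\int_0^1\int_{\R^2}f\,dy\,dx\,dt .
\]
The function $\tbr D$ is lower semicontinuous on $\mathcal S$, and it is bounded by Lemma \ref{lem-small} (ii). Define the measures
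\[
\mu_n=\iint\varphi_n(s,a)\,\delta_{\tau_{s,a}u}\,ds\,da .
\]
By Lemma \ref{lem-small} (ii) and the bounds on $\varphi_n$,
\begin{equation}\label{mun}
\int\tbr D\,d\mu_n\lesssim1,\qquad\int\tbr{d_c}\,d\mu_n=\iint\varphi_nd_c\,dz\,dt+O(R_n^{-1/2}).
\end{equation}

Each $\Phi\in C_c(\mathcal S\setminus\{0\})$ is dominated by a finite sum of multiples of functions $\tbr{v^2}\circ\tau_{0,a}$. So the integral of $|\Phi(\tau_{s,a}u)|$ over a square of side $CR_n$ is $O(R_n)$. It follows that $\int\Phi\,d\mu_n$ is bounded, and that $\int(\Phi\circ\tau_{s,a}-\Phi)d\mu_n=O(R_n^{-1/2})$ for fixed $(s,a)$. Hence a subsequence of $\mu_n$ converges vaguely to a Radon measure $\mu$ on $\mathcal S\setminus\{0\}$ that is invariant under all $\tau_{s,a}$. We claim that
\begin{equation}\label{lsc}
\int\tbr D\,d\mu<\infty,\qquad\liminf_{n\to\infty}\int\tbr{d_c}\,d\mu_n\ge\int\tbr{d_c}\,d\mu .
\end{equation}

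For the nonnegative quadratic terms this follows from lower semicontinuity. To treat the cubic terms, let $m(v)$ be the supremum of $\norm{v(t)}_{L^2(\Gamma)}$ over $0\le t\le1$ and the cubes $\Gamma\subset\{0\le x\le1\}$. By \eqref{axis}, $m$ is continuous on $\mathcal S$. By \eqref{cube},
\[
|\tbr{v^3}|+|\tbr{vv_x^2}|\lesssim m\tbr D .
\]
The functions $\tbr{v^3}$ and $\tbr{vv_x^2}$ are continuous on $\mathcal S$. Indeed, cubes far from the axis contribute uniformly little, by \eqref{cube} and \eqref{axis}. On bounded sets, convergence in $\mathcal S$ and the bound on $\nabla v_x$ imply convergence of $v$ and $v_x$ in $L^2_tL^4$. Now $\{m\ge\eps\}$ is a compact subset of $\mathcal S\setminus\{0\}$, and $\{m\le2\eps\}$ contributes $O(\eps)$ by \eqref{mun}. So the integrals of the cubic terms converge, and \eqref{lsc} holds.

\emph{Step 2. Reduction to global quantities.} Define
\[
d\PP=\frac{\tbr{v^2}}{M(v)}\,d\mu,\qquad\EE[f]=\int\Bigl(\int_0^1\!\!\int f\,dz\,dt\Bigr)d\PP .
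\]
The measure $\PP$ is finite on $\{M(v)\ge\eps\}$ for each $\eps>0$. Conservation of mass gives $\sum_{k\in\Z}\tbr{v^2}\circ\tau_{s,k}=M(v)$ for every $s$. By the invariance of $\mu$, for Borel functions $\Phi,\Psi\ge0$,
\[
\int\Phi\sum_{k\in\Z}\Psi\circ\tau_{0,k}\,d\mu=\int\Psi\sum_{k\in\Z}\Phi\circ\tau_{0,k}\,d\mu .
\]
These two identities have two consequences. First, $\EE[f]=\int\tbr f\,d\mu$. Second, if $\Phi$ is a functional on $H^1$ that is invariant under translations in $x$, then $\Phi(v(0))$ and $\Phi(v(1))$ have the same integral with respect to $\PP$.

In particular $\EE[D]<\infty$. So $\PP$-almost every $v$ lies in $L^2((0,1),H^2)$ and satisfies \eqref{ell} on $[0,1]$. Thus $L(v)=\int\ell_c$ is conserved on $[0,1]$. Let $h$ be a bounded Borel function of $(M(v),L(v))$ that vanishes when $M(v)$ is small. For every functional $\Phi$ as above that is bounded on the ball of radius $K$, we obtain
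\begin{equation}\label{stat}
\int h\,\bigl(\Phi(v(1))-\Phi(v(0))\bigr)d\PP=0 .
\end{equation}

\emph{Step 3. The transverse virial identity.} Let $a(y)=y\chi(y/r)$, where $\chi\in C_c^\infty(\R^2)$ equals $1$ near $0$. Let $\mathcal A=a\cdot\nabla_y+\frac12\operatorname{div}a$. Let $P_\delta$ be the Fourier projection onto $|\xi|>\delta$. The operators $\mathcal A$ and $\partial_x^{-1}P_\delta$ are skew-symmetric and commute. So $\Phi(v)=(\mathcal A\partial_x^{-1}P_\delta v,v)_{L^2}$ satisfies
\[
\frac d{dt}\Phi(v)=2(\mathcal AP_\delta v,w)_{L^2}.
\]
We apply \eqref{stat} and let $\delta\to0$. Dominated convergence gives $\EE[h\,w\,\mathcal Av]=0$. Integration by parts gives
\[
\int w\,\mathcal Av=\int\Bigl(-\sum_{i,k}\partial_{y_i}a_k\,v_{y_i}v_{y_k}+\frac14(\Delta\operatorname{div}a)v^2+\frac16(\operatorname{div}a)v^3\Bigr).
\]
Letting $r\to\infty$, we get $\EE[h(|\nabla_yv|^2-\frac13v^3)]=0$. By \eqref{alg} this means
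\begin{equation}\label{virial}
\EE[h(j-cv^2)]=\EE[h\,\ell_c].
\end{equation}

\emph{Step 4. The interaction identity.} Let $b(x)=r\arctan(x/r)$ and
\[
\Phi(v)=\iint b(x'-x)\,v^2(z)\,\ell_c(z')\,dz\,dz' .
\]
By Lemma \ref{lem-id},
\[
\frac d{dt}\Phi(v)=\iint b'(x'-x)\bigl(v^2(z)d_c(z')-(j-cv^2)(z)\ell_c(z')\bigr)dz\,dz'+O(r^{-2}).
\]
We apply \eqref{stat}, let $r\to\infty$, and use \eqref{virial} with $hL$ in place of $h$. We obtain
\[
\EE[hM(v)d_c]=\EE[hL(j-cv^2)]=\int hL^2\,d\PP .
\]
Taking $h=M(v)^{-1}\mathbf 1_{M(v)\ge\eps}$ and letting $\eps\to0$ gives
\[
\int\tbr{d_c}\,d\mu=\EE[d_c]=\int\frac{L(v)^2}{M(v)}\,d\PP\ge0 .
\]
With \eqref{mun} and \eqref{lsc}, this proves \eqref{goal}.
\end{proof}

\section{Asymptotic speeds}

The error in Proposition \ref{prop-mono} need not be summable over dyadic scales. We overcome this by working near the extremal values of $\Lambda_c$, where Lemma \ref{lem-small} (iii) becomes available. For $c>0$ define
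\[
\lambda(c)=\lim_{n\to\infty}\sup\{\Lambda_c(t,X,R);\ t\ge n,\ R\ge n,\ X\in\R\}.
\]
By \eqref{affine}, $\lambda$ is convex, nonincreasing and Lipschitz. Letting $X\to\pm\infty$ gives
\begin{equation}\label{lam0}
\lambda(c)\ge\max\{0,-6E(u_0)-cM\}.
\end{equation}
Since $\sqrt\psi$ is Lipschitz, the argument for \eqref{cubic} shows that $\Lambda_c\lesssim R^{-2}$ when $c$ is large. Hence $\lambda(c)=0$ for large $c$.

We call a speed $s>0$ \emph{free} if $\norm{u(t)}_{H^1(|x-st|<\gamma t)}\to0$ as $t\to\infty$ for some $\gamma>0$.

\begin{lemma}\label{lem-free}
Let $I\subset(0,\infty)$ be a compact interval and let $I'\subset I$ be an open interval. Suppose that $\int_{x/t\in I'}u(t)^2\le m_I$ for all large $t$. Then every $s\in I'$ is free. Moreover, $\int_{x>st}u^2$ and $\int_{x>st}\ell_c$ have limits as $t\to\infty$, which do not depend on $s\in I'$.
\end{lemma}

\begin{proof}
Fix $s\in I'$ and a small $\gamma>0$. We apply Lemma \ref{lem-small} (iii) with $c$ close to $s$. The choice $X=st$, $R=2\gamma t$ gives
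\begin{equation}\label{diss}
\int_1^\infty\norm{u(t)}_{H^1(|x-st|<3\gamma t/2)}^2\frac{dt}t<\infty .
\end{equation}
Next take $X=(s\pm\gamma/2)t$ and $R=\gamma t$, and denote the cutoffs by $\phi^\pm$. The bounded functions $\int\phi^\pm\ell_c$ are nondecreasing up to integrable errors, so they converge. Using two values of $c$, we see that $\int\phi^\pm u^2$ converge as well.

By \eqref{diss}, the limits of $\int(\phi^--\phi^+)u^2$ and $\int(\phi^--\phi^+)\ell_c$ are zero. H\"older's inequality gives $\int(\phi^--\phi^+)|u|^3\to0$, and hence $\int(\phi^--\phi^+)|\nabla u|^2\to0$. So $s$ is free. The limits in the statement therefore exist and are locally constant in $s$.
\end{proof}

\begin{proposition}\label{prop-diff}
If $\lambda$ is differentiable at $c>0$, then $c$ is free and
\[
\lim_{t\to\infty}\int_{x>ct}\ell_c=\lambda(c),\qquad\lim_{t\to\infty}\int_{x>ct}u^2=-\lambda'(c).
\]
\end{proposition}

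\begin{proof}
Let $I=[c/2,2c]$ and $0<m\le m_I$. We call $(t,X,R)$ \emph{$\delta$-extremal} if $\Lambda_c(t,X,R)\ge\lambda(c)-\delta$.

\emph{Step 1.} Choose a small $h>0$ with $\lambda(c\pm h)\le\lambda(c)\pm h\lambda'(c)+hm/4$, and put $\delta_0=hm/8$. For $t$ and $R$ large, $\Lambda_c\mp hN\le\lambda(c\pm h)+\delta_0$ by \eqref{affine}. So every $\delta_0$-extremal triple with $t$ and $R$ large satisfies
\begin{equation}\label{Nm}
|N(t,X,R)+\lambda'(c)|\le m/2 .
\end{equation}

\emph{Step 2.} Choose $0<\eps<c/2$ with $8\eps M\le\delta_0$, and put $A=4/\eps$. Let $(t,X,R)$ be $\delta_0/2$-extremal with $t$ and $R$ large. By \eqref{affine} and Proposition \ref{prop-mono} for the speeds $c\pm\eps$, both triples
\[
(t+AR,\ X+cAR\pm4R,\ R)
\]
are $\delta_0$-extremal. By \eqref{Nm} their values of $N$ differ by at most $m$. Hence
\begin{equation}\label{gap}
\int_{|x-X-cAR|\le3R}u(t+AR)^2\le m .
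\end{equation}

\emph{Step 3.} Let $0<\delta<\delta_0/4$, and take a $\delta$-extremal triple $(t_0,X_0,R_0)$ with $t_0$ and $R_0$ large. Set
\[
X(t)=X_0+c(t-t_0),\qquad R(t)=\max\{R_0,|t-t_0|/A\},\qquad t_k=t_0+2^{k-1}AR_0\ \ (k\ge1).
\]
By Proposition \ref{prop-mono}, $(t,X(t),R(t))$ is $3\delta/2$-extremal on $[t_0,t_1]$.

Suppose that it is $2\delta$-extremal on $[t_0,t_k]$. The map $t\mapsto t'=t+AR(t)$ sends $[t_0,t_k]$ onto $[t_1,t_{k+1}]$, and $R(t')\le2R(t)$. So \eqref{gap} gives
\begin{equation}\label{gap2}
\int_{|x-X(t)|\le3R(t)/2}u(t)^2\le m\qquad(t_1\le t\le t_{k+1}).
\end{equation}
Lemma \ref{lem-small} (iii) now applies on $[t_1,t_{k+1}]$. Its total error is at most $CAR_0^{-2}$, which is less than $\delta/2$ independently of $k$. So the triple is $2\delta$-extremal on $[t_0,t_{k+1}]$. By induction, this and \eqref{gap2} hold for all $t\ge t_1$.

By \eqref{gap2} and Lemma \ref{lem-free}, all speeds $s$ with $|s-c|<1.4/A$ are free. Hence $\Lambda_c(t,X(t),R(t))$ tends to $\lim\int_{x>ct}\ell_c$, and this limit lies in $[\lambda(c)-2\delta,\lambda(c)]$. Since $\delta$ is arbitrary, the first formula follows. The second follows from \eqref{Nm}, since $m$ is arbitrary.
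\end{proof}

\begin{corollary}\label{cor-corner}
The function $\lambda$ is piecewise affine, with finitely many corners in $[\beta,\infty)$ for each $\beta>0$. If $F\subset(0,\infty)$ is a closed interval, bounded or not, that contains no corner, then $\norm{u(t)}_{H^1(x/t\in F)}\to0$.
\end{corollary}

\begin{proof}
Let $s_1<s_2$ be points of differentiability in a compact interval $I$, with $\lambda'(s_2)-\lambda'(s_1)<m_I$. By Proposition \ref{prop-diff}, the mass in $s_1t<x<s_2t$ is eventually less than $m_I$. By Lemma \ref{lem-free} it tends to zero, so $\lambda'(s_1)=\lambda'(s_2)$. Thus $\lambda'$ is a step function in the interior of $I$, with jumps at least $m_I$. Recall also that $\lambda$ vanishes for large $c$.

For compact $F$ the last assertion holds because all speeds in $F$ are free. For large $c$, both limits in Proposition \ref{prop-diff} vanish, and this implies $\norm{u(t)}_{H^1(x>ct)}\to0$.
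\end{proof}

Fix a corner $c_*$, and $\gamma>0$ such that $[c_*-2\gamma,c_*+2\gamma]\subset(0,\infty)$ contains no other corner. The function $\lambda$ is affine on each side of $c_*$. So Proposition \ref{prop-diff} gives, for $0<|s-c_*|\le2\gamma$,
\begin{equation}\label{sides}
\lim_{t\to\infty}\int_{x>st}\ell_{c_*}=\lambda(s)+(c_*-s)\lambda'(s)=\lambda(c_*).
\end{equation}
The next proposition shows that the mass near the ray $x=c_*t$ moves with speed $c_*$ at every intermediate scale.

\begin{proposition}\label{prop-rigid}
Let $A>0$. If $t\to\infty$, $R\to\infty$, $|X-c_*t|+R=o(t)$ and $|T|\le AR$, then
\[
N(t+T,X+c_*T,R)-N(t,X,R)\to0 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal W=\{(t,X,R);\ |X-c_*t|+R\le\gamma t\}$. We first show that
\begin{equation}\label{window}
\Lambda_{c_*}(t,X,R)\to\lambda(c_*)\quad\text{as }t,R\to\infty\text{ in }\mathcal W .
\end{equation}

This holds along any sequence on which $(|X-c_*t|+R)/t$ stays away from zero. Indeed, by Corollary \ref{cor-corner} the $H^1$ norm of $u$ in $|x-c_*t|\le2\gamma t$ is concentrated in a region $|x-c_*t|=o(t)$. On that region the cutoff is asymptotically constant. So $\Lambda_{c_*}$ is asymptotically a convex combination of the two quantities in \eqref{sides} with $s=c_*\pm2\gamma$.

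Let $\lambda_*(c)$ be the lower limit of $\Lambda_c$ as $t,R\to\infty$ in $\mathcal W$. This function is concave and Lipschitz. If \eqref{window} fails, then $\lambda_*(c_*)<\lambda(c_*)$. Choose $0<c<c_*$ at which $\lambda_*$ is differentiable and $\lambda_*(c)<\lambda(c_*)$. Now call a triple in $\mathcal W$ $\delta$-extremal if $\Lambda_c\le\lambda_*(c)+\delta$. Since $\Lambda_c\ge\Lambda_{c_*}$, the previous paragraph shows that for small $\delta$
\begin{equation}\label{micro}
|X-c_*t|+R=o(t)\quad\text{along $2\delta$-extremal triples with }t,R\to\infty .
\end{equation}

We run Steps 1--3 in the proof of Proposition \ref{prop-diff} backward in time, and write $A'$ for the constant $A$ of that proof. Step 1 gives \eqref{Nm} with $\lambda_*'(c)$ in place of $\lambda'(c)$, all inequalities for $\Lambda$ being reversed. Proposition \ref{prop-mono} and Lemma \ref{lem-small} (iii) bound $\Lambda$ at an earlier time from above by its value at a later time. So Step 2 applies to the triples $(t-A'R,X-cA'R\pm4R,R)$, and Step 3 applies for $t\le t_0$ with the same formulas for $X(t)$ and $R(t)$. The induction continues as long as the triples involved belong to $\mathcal W$.

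By \eqref{micro} applied to $(t_0,X_0,R_0)$, they do belong to $\mathcal W$ for $(1-\kappa)t_0\le t\le t_0$, where $\kappa>0$ is small and fixed and $t_0$ is large. At $t=(1-\kappa)t_0$ we obtain a $2\delta$-extremal triple with $R\ge\kappa t_0/A'$. As $t_0\to\infty$ this contradicts \eqref{micro}. Hence \eqref{window} holds.

To finish the proof we may assume $T\ge0$. For small fixed $h>0$, Proposition \ref{prop-mono} with $c=c_*\pm h$, together with \eqref{affine} and \eqref{window}, gives
\[
\pm\bigl(N(t+T,X+(c_*\pm h)T,R)-N(t,X,R)\bigr)\le o(1).
\]
Replacing $c_*\pm h$ by $c_*$ changes $N$ by at most $ChA$. We conclude by letting $h\to0$.
\end{proof}

\section{Soliton resolution}

We keep the corner $c_*$ and the number $\gamma$ fixed as in Section 5.

\begin{lemma}\label{lem-limit}
Let $t_n\to\infty$ and $a_n/t_n\to c_*$. Every weak limit in $H^1$ of $u(t_n,\cdot+a_n\eo)$ is either zero or $Q_{c_*}(\cdot-a\eo)$ for some $a\in\R$.
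\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $\tau_{t_n,a_n}u\to v$ in $\mathcal S$. We may also assume that the measures $(\int u(t_n,x+a_n,y)^2dy)dx$ converge vaguely to a finite measure $\mathfrak m$ on $\R$. We verify the hypothesis of Theorem \ref{liouville} for $v$.

Fix $0<\eps<B$ and let $R=\eps|T|/4$. The mass of $v(T)$ in $\eps|T|\le x-c_*T\le B|T|$ is at most the lower limit, as $n\to\infty$, of
\[
N(t_n+T,a_n+c_*T+3R,R)-N(t_n+T,a_n+c_*T+B|T|+R,R).
\]
By Proposition \ref{prop-rigid}, this lower limit is at most $\mathfrak m([2R,\infty))+o(1)$ as $|T|\to\infty$. So it tends to zero. The region on the left of the ray is treated in the same way. Using \eqref{speed} and letting $B\to\infty$, we get
\begin{equation}\label{xconc}
\lim_{T\to\pm\infty}\int_{|x-c_*T|>\eps|T|}v(T)^2=0\quad\text{for every }\eps>0 .
\end{equation}

It remains to control $y$. We scale to $c_*=1$ and pass to the moving frame \eqref{ZKm}. Apply Lemma \ref{lem-exp} to $v$ with $\nu=(\frac35,\frac45,0)$, $\rho=1$ and $\kappa=-\eps$. By \eqref{axis} and \eqref{xconc}, $X(t)=o(t)$. Hence for $t\ge0$
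\[
\int\phi\,v(t)^2\le\int\phi\,v(0)^2+Ce^{-b}\int_0^\infty e^{X(s)-\eps s}ds ,
\]
and the right side tends to zero as $b\to\infty$. Therefore the mass of $v(t)$ in $\nu\cdot z>2\eps t$ tends to zero as $t\to\infty$. By \eqref{xconc} and axisymmetry, so does the mass in $|y|>C\eps t$. The limit $t\to-\infty$ follows by the reflection $(t,z)\mapsto(-t,-z)$.

Theorem \ref{liouville} now applies. The center of the solitary wave lies on the axis because $v$ is axisymmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. Decomposition at a corner.} Let $\chi\in C_c^\infty((c_*-\gamma,c_*+\gamma))$ equal $1$ near $c_*$, and let $U(t)=\chi(x/t)u(t)$. Let $m_*>0$ be the jump of $\lambda'$ at $c_*$. By Proposition \ref{prop-diff}, Corollary \ref{cor-corner} and \eqref{sides},
\begin{equation}\label{ME}
M(U(t))\to m_*,\qquad6E(U(t))+c_*M(U(t))\to0 .
\end{equation}

Take any sequence $t_n\to\infty$. We extract solitary waves one at a time, passing to subsequences. Suppose that we have found $a_n^1,\dots,a_n^k$ with $a_n^i/t_n\to c_*$ and with mutual distances tending to infinity, such that
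\[
r_n=U(t_n)-\sum_{i=1}^kQ_{c_*}(\cdot-a_n^i\eo)
\]
satisfies $r_n(\cdot+a_n^i\eo)\rightharpoonup0$ for each $i$. We start with $k=0$. By weak convergence, the Brezis--Lieb lemma \cite{BL}, \eqref{poh} and \eqref{ME},
\begin{equation}\label{rn}
M(r_n)\to m_*-kM(Q_{c_*}),\qquad6E(r_n)+c_*M(r_n)\to0 .
\end{equation}

If $r_n$ does not tend to zero in $L^3$, then by \eqref{cube} there are cubes on which its $L^2$ norm is bounded below. By \eqref{axis} they stay at bounded distance from the axis. So $r_n(\cdot+a_n\eo)$ has a nonzero weak limit for some $a_n$. Corollary \ref{cor-corner} gives $a_n/t_n\to c_*$, and necessarily $|a_n-a_n^i|\to\infty$ for each $i$. Thus this limit is also the weak limit of $u(t_n,\cdot+a_n\eo)$. By Lemma \ref{lem-limit} it provides one more solitary wave.

By the first limit in \eqref{rn} the process stops. Then $r_n\to0$ in $L^3$, and the second limit gives $3\norm{\nabla r_n}_{L^2}^2+c_*\norm{r_n}_{L^2}^2\to0$. In particular $k=m_*/M(Q_{c_*})$ does not depend on the sequence. It follows that for large $t$ there are $a_1(t)>\dots>a_k(t)$, with mutual distances tending to infinity, such that
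\[
\Bigl\|U(t)-\sum_{i=1}^kQ_{c_*}(\cdot-a_i(t)\eo)\Bigr\|_{H^1}\to0 .
\]

By the implicit function theorem we can change each $a_i(t)$ by $o(1)$ so that
\[
\bigl(u(t),\partial_xQ_{c_*}(\cdot-a_i(t)\eo)\bigr)_{L^2}=0 .
\]
These solutions are locally unique and $u\in C(\R,H^1)$, so the $a_i$ are of class $C^1$. Differentiating in $t$ gives
\[
\dot a_i\bigl(u,\partial_x^2Q_{c_*}(\cdot-a_i\eo)\bigr)_{L^2}=\bigl\langle\Delta u+u^2,\partial_x^2Q_{c_*}(\cdot-a_i\eo)\bigr\rangle .
\]
Since $\Delta Q_{c_*}+Q_{c_*}^2=c_*Q_{c_*}$, we conclude that $\dot a_i\to c_*$.

\emph{Step 2. Conclusion in the half space.} We list the corners in decreasing order, each repeated $k$ times, as $c_1\ge c_2\ge\cdots$. We let $x_j$ be the corresponding functions $a_i$, extended to $[0,\infty)$. Step 1 and Corollary \ref{cor-corner} give (i) and the convergence in $H^1(x>\beta t)$. Since $\lambda$ vanishes for large $c$, the values of the jumps give
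\[
\lambda(c)=\sum_j(c_j-c)_+M(Q_{c_j}).
\]
Letting $c\to0$ in $-\lambda'(c)\le M$ and in \eqref{lam0}, and using \eqref{poh}, we obtain (iii).

\emph{Step 3. The conical region.} Let $\nu$ be a unit vector with $\nu_1>1/2$, and let $s$ be a free speed. We claim that for some $\delta>0$
\begin{equation}\label{oblique}
\int_{|\nu\cdot z-\nu_1st|<\delta t}u(t)^2\to0 .
\end{equation}
For small $\delta'>0$ and $s'$ close to $s$, let $\phi=\psi((\nu\cdot z-\nu_1s't)/(\delta't))$. The mass of $u(t)$ in the cubes that meet the support of $\nabla\phi$ tends to zero uniformly. Near the axis this holds because $s$ is free, and far from the axis it holds by \eqref{axis}. So \eqref{mass}, \eqref{cube} and \eqref{B} give, for large $t$ and some $k'>0$,
\[
\frac d{dt}\int\phi u^2\le-k'\int\phi_xu^2+Ct^{-3}.
\]
Hence $\int\phi u^2$ converges and $\iint\phi_xu^2<\infty$. Comparing two values of $s'$ as in Lemma \ref{lem-free}, we obtain \eqref{oblique}.

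Now let $p=(p_1,p')$ satisfy $p'\ne0$ and $p_1+|p'|\tan\alpha\ge\beta$. Choose $\alpha'\in[\alpha,\pi/3)$ such that $s=p_1+|p'|\tan\alpha'$ is not a corner, and take $\nu=(\cos\alpha',\sin\alpha'\,p'/|p'|)$. By \eqref{oblique}, $p$ has a neighborhood $V$ with $\int_{z/t\in V}u^2\to0$.

Choose $0<\beta'<\beta$ such that $[\beta',\beta)$ contains no corner. By Step 2, $r_\beta\to0$ in $L^2(x>\beta't)$. For each $B$, the set
\[
\{p;\ p_1\le\beta',\ p_1+|p'|\tan\alpha\ge\beta,\ |p|\le B\}
\]
is compact and does not meet the axis. So the mass of $u(t)$ at the points $z$ with $z/t$ in this set tends to zero. By \eqref{speed}, the mass in $|z|>Bt$ is eventually $O(B^{-1})$. Letting $B\to\infty$ completes the proof of (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. \textbf{9} (1999), 29--66.

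\bibitem{BL} H. Brezis and E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons}, Arch. Ration. Mech. Anal. \textbf{220} (2016), 639--710.

\bibitem{dB} A. de Bouard, \emph{Stability and instability of some nonlinear dispersive solitary waves in higher dimension}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{126} (1996), 89--112.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. \textbf{1} (2013), 75--144.

\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. \textbf{5} (1983), 97--116.

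\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, \emph{Asymptotic stability of solitary waves of the 3D quadratic Zakharov--Kuznetsov equation}, Amer. J. Math. \textbf{145} (2023); arXiv:2006.00193.

\bibitem{FFMP} J. Faya, P. Figueroa, C. Mu\~noz and F. Poblete, \emph{Uniqueness of quasimonochromatic breathers for the generalized Korteweg--de Vries and Zakharov--Kuznetsov models}, arXiv:2404.09100.

\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{87} (1982), 429--447.

\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. \textbf{7A} (1981), 369--402.

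\bibitem{HK} S. Herr and S. Kinoshita, \emph{Subcritical well-posedness results for the Zakharov--Kuznetsov equation in dimension three and higher}, Ann. Inst. Fourier \textbf{73} (2023); arXiv:2001.09047.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem{K} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. \textbf{8} (1983), 93--128.

\bibitem{KRS} C. Klein, S. Roudenko and N. Stoilov, \emph{Numerical study of soliton stability, resolution and interactions in the 3D Zakharov--Kuznetsov equation}, Phys. D \textbf{423} (2021); arXiv:2012.15225.

\bibitem{KSS} C. Klein, J.-C. Saut and N. Stoilov, \emph{Numerical study of the transverse stability of line solitons of the Zakharov--Kuznetsov equations}, arXiv:2204.11646.

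\bibitem{KV} P. Kuchment and B. Vainberg, \emph{On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials}, Comm. Partial Differential Equations \textbf{25} (2000), 1809--1826.

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Ration. Mech. Anal. \textbf{105} (1989), 243--266.

\bibitem{LLS} D. Lannes, F. Linares and J.-C. Saut, \emph{The Cauchy problem for the Euler--Poisson system and derivation of the Zakharov--Kuznetsov equation}, Progr. Nonlinear Differential Equations Appl. \textbf{84} (2013), 181--213.

\bibitem{MM1} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. \textbf{157} (2001), 219--254.

\bibitem{MM2} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. \textbf{341} (2008), 391--427.

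\bibitem{MMPP} A. M\'endez, C. Mu\~noz, F. Poblete and J. C. Pozo, \emph{On local energy decay for large solutions of the Zakharov--Kuznetsov equation}, arXiv:2007.04918.

\bibitem{MP} L. Molinet and D. Pilod, \emph{Bilinear Strichartz estimates for the Zakharov--Kuznetsov equation and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 347--371.

\bibitem{PV1} D. Pilod and F. Valet, \emph{Asymptotic stability of a finite sum of solitary waves for the Zakharov--Kuznetsov equation}, arXiv:2312.17721.

\bibitem{PV2} D. Pilod and F. Valet, \emph{Dynamics of the collision of two nearly equal solitary waves for the Zakharov--Kuznetsov equation}, arXiv:2403.02262.

\bibitem{PlV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{RT} F. Rousset and N. Tzvetkov, \emph{Transverse nonlinear instability of solitary waves for some Hamiltonian PDE's}, J. Math. Pures Appl. \textbf{90} (2008), 550--590.

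\bibitem{T} T. Tao, \emph{Two remarks on the generalised Korteweg--de Vries equation}, Discrete Contin. Dyn. Syst. \textbf{18} (2007), 1--14.

\bibitem{TF} S. K. Turitsyn and G. E. Fal'kovich, \emph{Stability of magnetoelastic solitons and self-focusing of sound in antiferromagnets}, Sov. Phys. JETP \textbf{62} (1985), 146--152.

\bibitem{Y1} Y. Yamazaki, \emph{Stability for line solitary waves of Zakharov--Kuznetsov equation}, J. Differential Equations \textbf{262} (2017); arXiv:1605.02584.

\bibitem{Y2} Y. Yamazaki, \emph{Center stable manifolds around line solitary waves of the Zakharov--Kuznetsov equation}, arXiv:1808.07315.

\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, \emph{On three dimensional solitons}, Sov. Phys. JETP \textbf{39} (1974), 285--286.

\end{thebibliography}
\end{document}
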